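\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\n}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\s}{\mathsf s}
\newcommand{\f}{\mathsf f}

\title{Random walk traces have bounded cutsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the trace of an $n$-step simple random walk on $\Z^d$, $d\geq 2$, can be broken into pieces of diameter at most $\eps\sqrt n$ by deleting a number of steps that stays bounded in probability as $n\to\infty$. Consequently the trace of Brownian motion is finitely ramified in every dimension $d\geq2$. This answers two questions on planar Brownian motion from the problem list of M\"orters and Peres. Any two components of the complement of the path are joined by an arc that meets the path in finitely many points, as asked by Werner, and the set of double points is totally disconnected.
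\end{abstract}

\section{Introduction}

The \textbf{trace} of a path $(x_m)_{0\leq m\leq n}$ is the multigraph that has one vertex for each point visited and one edge for each step. The time $m$ is a \textbf{cut time} if deleting the step from $x_m$ to $x_{m+1}$ separates $x_0$ from $x_n$. Cut times of lattice walks were first considered by Erd\H os and Taylor \cite{ET}. Burdzy \cite{Bu} discovered that even planar Brownian motion has them, and Lawler \cite{La} determined their order of magnitude for walks in two and three dimensions in terms of the intersection exponent. For general transient chains, the work of James and Peres \cite{JP} and of Benjamini, Gurel-Gurevich and Schramm \cite{BGS} led to the theorem of Halberstam and Hutchcroft \cite{HH} that polynomial decay of the Green's function along the walk guarantees infinitely many cut times.

Cut times divide the trace into a string of beads. In high dimensions all the beads are small, so this describes the large-scale structure of the trace completely. In dimensions two and three some beads are as large as the whole trace. Inside such a bead many strands of the walk cross one another on every scale, and it is natural to ask whether the bead can still be taken apart by a bounded number of cuts.

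For planar Brownian motion this is a well-known problem. Werner asked whether one can travel between any two components of the complement of the path while crossing the path only finitely often. His question appears in the lists of open problems of M\"orters and Peres \cite{MP} and of Burdzy \cite{BuP}, and the first list also asks whether the set of double points is totally disconnected. The closest result that we know of is due to Gwynne and Pfeffer \cite{GP}, who proved an analogue for $\mathrm{SLE}_\kappa$, for $\kappa$ in an explicit subinterval of $(4,8)$, using an encoding by stable processes.

In this paper we show that boundedly many cuts always suffice.

\begin{theorem}\label{thm:main}
For every $d\geq2$ and $\eps>0$ there exists $N<\infty$ such that the following holds for every $n\geq 1$. With probability at least $1-\eps$, one can delete at most $N$ steps from the trace of an $n$-step simple random walk on $\Z^d$ so that every remaining component has Euclidean diameter at most $\eps\sqrt n$.
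\end{theorem}

In particular, the maximal number of edge-disjoint paths of diameter greater than $\eps\sqrt n$ in the trace is tight.

\begin{remark}
The theorem is false for $d=1$. For $d\geq4$ cut times alone suffice, so the content lies in dimensions two and three. The proof uses compactness and gives no explicit bound on $N$.
\end{remark}

Since $N$ does not depend on $n$, the theorem passes to the scaling limit.

\begin{theorem}\label{thm:BM}
Let $Y$ be a Brownian motion in $\R^d$, $d\geq2$. Almost surely, for every $\eps>0$, the set $Y[0,1]$ is a union of finitely many compact sets of diameter at most $\eps$, any two of which have only finitely many points in common. These sets can be chosen so that each common point is visited exactly once by $Y$.
\end{theorem}

In the language of continuum theory, the Brownian trace is a regular curve. We deduce positive answers to both questions above.

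\begin{corollary}\label{cor}
Let $Y$ be a planar Brownian motion. The following hold almost surely.
\begin{enumerate}
\item Any two points of $\R^2\setminus Y[0,1]$ are joined by an arc that meets $Y[0,1]$ in finitely many points.
\item The set of double points of $Y[0,1]$ is totally disconnected.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor} given Theorem \ref{thm:BM}]
The sets provided by the theorem partition the double points into finitely many relatively closed sets of diameter at most $\eps$. This proves the second claim.

For the first, fix an open annulus and take $\eps$ smaller than its width. Let $E_0$ be the union of the closed inner disc with those sets of the decomposition that meet it. Let $E_1$ be the union of the closed exterior with the remaining sets. Then $P=E_0\cap E_1$ is finite. Choose a smooth function on $\R^2\setminus P$ that equals $i$ on $E_i\setminus P$, and let $Z$ be the level set of a regular value in $(0,1)$. The compact set $Z\cup P$ separates the two boundary circles and meets $Y[0,1]$ only in $P$.

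Each component of $Z$ is a circle or an open arc whose ends converge to points of $P$, and these components accumulate only at $P$. Hence $Z\cup P$ has countably many path components, all closed, and by Sierpi\'nski's theorem they are its components. One of them separates the boundary circles. Thus every annulus contains a path-connected separating set that meets $Y[0,1]$ in finitely many points.

Now place a finite sequence of small thin annuli along the segment between the two given points, each crossing the next. Consecutive separating sets intersect, and the first and last lie in the complementary components of the two points. This gives the required arc.
\end{proof}

\medskip
\textbf{Relation to earlier methods.} As in \cite{HH}, we embed the walk in a continuous object and collect a small chance of a cut from each of many scales. Here the object is the Gaussian free field on the cable graph, through the couplings of Le Jan \cite{LJ}, Lupu \cite{Lu}, Lupu and Werner \cite{LW}, Werner \cite{We}, and Aru, Lupu and Sep\'ulveda \cite{ALS1}. We exploit the randomness that remains in a path once its crossing numbers are known, which is also the subject of the Diaconis--Freedman conjecture proved in \cite{HH2}.

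Our argument is an essential enhancement argument in the spirit of Aizenman and Grimmett \cite{AG}. The idea of trading local Gaussian variables against a percolation parameter, one scale at a time, appears in \cite{DGRSY}. Other disconnection theorems for the planar free field are proved in \cite{APP,AGS}.

\medskip
\noindent\textbf{Organisation.} Theorem \ref{thm:main} is proved in Section \ref{sec:main}. We outline the argument in Section \ref{sec:strategy} and set up the model in Section \ref{sec:field}. Sections \ref{sec:stab}--\ref{sec:descent} prove the central proposition, and Section \ref{sec:complete} deduces the theorem. Theorem \ref{thm:BM} is proved in Section \ref{sec:BM}.

\medskip
\noindent\textbf{Notation.} We write $\D(x,r)$ for an open disc. The mesh $\delta$ is always a negative power of $2$, and paths on $\delta\Z^2$ take one step every $\delta^2$ units of time. A path \textbf{$\eps$-shadows} a path $\gamma$ if it lies in the $\eps$-neighbourhood of $\gamma$ and its two ends are within $\eps$ of those of $\gamma$.

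\section{Proof of the main theorem}\label{sec:main}

The general case will follow from the planar one by projection, so we take $d=2$ until the end of the section.

\subsection{The overarching strategy}\label{sec:strategy}

The walk can be placed inside the positive set of a free field $\phi$. A curve on which $\phi<0$ is then a barrier that the walk never crosses. There are too few such curves for our purposes, but when $H$ is large there are curves on which $\phi<H$ near any prescribed segment. We lower the level from $H$ to $0$ in steps of a fixed size $c$. The price of each step is that the barrier may also pass through finitely many small discs, each of which can be separated from the distant parts of the walk by deleting at most $K$ steps. We call such discs \emph{sealed}.

Given the field, the walk is still random. We show that at a typical location it has conditional probability at least $p$ of sealing a disc. Inside a sealed disc we may lower the field for free. A rare large decrease of a Gaussian coordinate can be balanced by a small increase in all other cases, leaving the law of the field unchanged. Doing this on many scales, we construct a second free field $\phi'$ that exceeds $\phi$ by $c$ at all relevant points outside the sealed discs. The two fields differ only on small scales, so their level sets have the same macroscopic shape. This gives one step of the descent.

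Two points need care. The decision to modify a coordinate must not depend on that coordinate, and the events that different discs are sealed are not independent. We deal with both by working from fine scales to coarse ones with local, invertible maps.

\subsection{The cable field and its paths}\label{sec:field}

Fix an integer $S\geq10$, and let $D=[-S,S]^2$, $D_1=[-S+1,S-1]^2$ and $D_2=[-S+2,S-2]^2$. Regard the edges of $\delta\Z^2$ with an endpoint in the interior of $D$ as line segments, and write $\cE(f,g)=\sum_e\nabla_ef\,\nabla_eg$. The \textbf{field with boundary value $a$} is the random function $\phi$ on these segments defined as follows. It equals $a$ on $\partial D$, its interior vertex values have density proportional to $e^{-\cE(\phi,\phi)/2}$, and it is interpolated along the edges by independent standard Brownian bridges of duration one. Fields in other squares and in annuli are defined in the same way. Smooth functions are identified with the linear interpolation of their lattice values.

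Call an edge \textbf{positive} or \textbf{negative} if $\phi$ has that sign on the whole edge. Put $J_{xy}=|\phi(x)\phi(y)|$. Given $\phi$, we construct paths in three stages.
\begin{enumerate}
\item Among the sets of positive and negative edges that have even degree at every interior vertex, choose one uniformly. Call its edges \emph{odd} and all other edges \emph{even}.
\item Put $\n(e)=0$ if $\phi$ has a zero on $e$. For the other edges, independently, let $\n(e)=j$ with probability $J_e^j/(j!\sinh J_e)$ for each $j\geq1$ of the parity of $e$, with any remaining mass at $0$. We call $\n$ the \textbf{current}.
\item Replace each $e$ by $\n(e)$ parallel \textbf{steps}. At each interior vertex, pair the incident steps uniformly and independently. We call the collection $W$ of pairings the \textbf{wiring}.
\end{enumerate}
Following the pairings produces unoriented loops and boundary-to-boundary excursions, on each of which $\phi$ has a constant sign.

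\begin{proposition}[\cite{LJ,Lu,LW,We,ALS1}]\label{prop:iso}
Let $a\geq0$. The loops form a random walk loop soup with intensity $1/2$. The excursions are positive and form an independent Poisson process, whose intensity gives mass $\frac12a^24^{-j}$ to each oriented excursion with $j$ interior visits.
\end{proposition}

Here is the calculation behind this form of the statement. The weight of the vertex values of $|\phi|$ together with the set $\omega$ of zero-free edges is proportional to
\[
e^{-2\sum_x\phi(x)^2}\,2^{k(\omega)}\prod_{e\in\omega}2\sinh J_e\prod_{e\notin\omega}e^{-J_e},
\]
where $k(\omega)$ counts the clusters that avoid $\partial D$. The number of choices in the first stage is proportional to $2^{|\omega|+k(\omega)}$. Summing over $\omega$ therefore gives $(|\phi|,\n)$ the weight $e^{-2\sum\phi(x)^2}\prod_eJ_e^{\n(e)}/\n(e)!$. Integrating out $|\phi(x)|$ at a vertex with $2m$ incident steps gives a constant times $(2m-1)!!\,4^{-m}$, and the uniform pairing cancels $(2m-1)!!$. What remains is the Poisson weight.

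\medskip
\textbf{Three standard facts.} We use the following throughout.
\begin{itemize}
\item \emph{Markov property.} Given $\phi$ outside an annulus, its restriction to the annulus is a harmonic function plus an independent zero-boundary field.
\item \emph{Contiguity.} Restrict fields to a fixed compact set in the interior of their domain, and let $\delta\to0$. By the Cameron--Martin formula, we obtain mutually contiguous laws if we change the domain, add a fixed smooth function, or add a function that is harmonic and uniformly bounded near the compact set.
\item \emph{High paths.} Given a curve in the interior of the domain and $\eps>0$, there is $M$ such that the following holds for small $\delta$. With probability at least $1-\eps$, the zero-boundary field exceeds $-M$ along a path that follows the curve to within $\eps$, and this path can be taken closed if the curve is. The same holds for minus the field.
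\end{itemize}
To see the third fact, give the field boundary value $M$. The number of excursions containing such a path is then Poisson with mean at least a constant times $M^2$.

\medskip
\textbf{Cells.} Let $L$ be a large universal power of $2$, fixed in Section \ref{sec:coupling}, and put $r_k=L^{-k}$. A \textbf{cell} $B$ of \textbf{level} $k$ has radius $r_B=r_k$ and centre $x_B\in r_k\Z^2\cap D_1$. We write
\[
B[t]=\{x:|x-x_B|\leq tr_B\},\qquad B(t,t')=\{x:tr_B<|x-x_B|<t'r_B\},
\]
and set $R_B=B(14,17)$, $Q_B=B(10,21)$ and $A_B=B(1,40)$. We call $R_B$ the \textbf{ring} of $B$.

Consider the positive steps incident to vertices of $R_B$, and discard the loops all of whose vertices lie in $R_B$. We say that $B$ is \textbf{$K$-sealed} if, after deleting at most $K$ further steps, no path in the remaining multigraph crosses $R_B$. This event, denoted $\cI_B$, is determined by the positive current near $R_B$ and the pairings in $R_B$.

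The step of the descent is the following proposition.

\begin{proposition}\label{prop:descent}
For every $a\geq0$ and $H$ there exist $c>0$ and $K<\infty$ with the following property. Let $h\leq H$ and $\eps>0$. If $n$ is sufficiently large, and $\delta$ is sufficiently small depending on $n$, then with probability at least $1-\eps$ every path in $\{\phi<h\}\cap D_2$ of diameter at least $\eps$ is $\eps$-shadowed by a path in
\[
\{\phi<h-c\}\ \cup\ \bigcup\bigl\{B[4]:B\text{ is a $K$-sealed cell with level in }(n,2n]\bigr\}.
\]
\end{proposition}

\subsection{Two stability lemmas}\label{sec:stab}

We use the following theorem of Aru, Lupu and Sep\'ulveda.

\begin{theorem}[\cite{ALS2}]\label{thm:ALS}
List the sign clusters of the zero-boundary field in $D$ by decreasing diameter. As $\delta\to0$, the field (in $H^{-1}$), the clusters (in the Hausdorff metric) and their signs converge jointly in law. The limiting clusters have diameters tending to zero, and they and their signs are measurable functions of the limiting field.
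\end{theorem}

\begin{lemma}\label{lem:shadow}
Fix $a,h$ and $\eps>0$. Along a sequence $\delta\to0$, let $\phi,\phi'$ be coupled fields with boundary value $a$ such that $\delta^2\sum_xf(x)(\phi-\phi')(x)\to0$ in probability for each smooth $f$. Then, with probability tending to one, every path in $\{\phi<h\}\cap D_2$ of diameter at least $\eps$ is $\eps$-shadowed by a path in $\{\phi'<h\}$.
\end{lemma}

\begin{proof}
We may assume that $\eps<1$. Let $f$ be smooth with compact support in the interior of $D$. By the Cameron--Martin formula, Theorem \ref{thm:ALS} also applies to $\psi=\phi-a+f$ and $\psi'=\phi'-a+f$. In any joint subsequential limit these two fields coincide, and hence so do their clusters. So with probability tending to one, each negative cluster of $\psi$ of diameter at least $\eps$ is within Hausdorff distance $\eps/10$ of a negative cluster of $\psi'$.

Given a path $\gamma$, let $G$ be the union of the closed squares of a grid of mesh $\eps/10$ that meet it. There are finitely many possible sets $G$, so we may fix one. Choose closed curves within $\eps/10$ of $G$, and disjoint from it, that separate it from the complement of its $\eps/10$-neighbourhood. Take $f$ equal to $a-h$ on $G$, at least $a-h$ within $\eps/2$ of $G$, and very large near these curves.

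By the existence of high paths, with probability as close to one as we wish, every negative cluster of $\psi$ that meets $G$ stays within $\eps/5$ of $G$. If $\phi<h$ on $\gamma$, then $\gamma$ lies in such a cluster. The nearby cluster of $\psi'$ lies in the region where $f\geq a-h$, so $\phi'<h$ on it. It contains the required path.
\end{proof}

The second lemma says that two walks which nearly meet have many intersections.

\begin{lemma}\label{lem:meet}
Let $X,X'$ be independent simple random walks on $\delta\Z^2$ with arbitrary starting points. For all $T,T',\tau,\eta>0$ there exist $\rho,c>0$ such that the following event has probability at most $\eta$ for small $\delta$: the sets $X[0,T]$ and $X'[0,T']$ come within distance $\rho$, but fewer than $c\delta^{-2}$ pairs of step times $(t,t')\in[0,T]\times[0,T'+\tau]$ satisfy $X_t=X'_{t'}$.
\end{lemma}

\begin{proof}
Let $\nu$ be the occupation measure of $X[0,T]$, with mass $\delta^2$ per step. From any starting point we have $\bbE\,\nu(\D(y,r))\leq Cr^2\log(1/r)$, so by the Markov property $\nu(\D(y,r))$ has an exponential tail on this scale. We combine a union bound with L\'evy's modulus of continuity. If $r_0$ is small, then for every $\rho<r_0$ and all small $\delta$, with probability at least $1-\eta/3$,
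\begin{align*}
\nu(\D(y,r))&\leq r^2\log^3(1/r)&&\text{for all $y$ and all $\delta\leq r\leq 4r_0$},\\
\nu(\D(y,r))&\geq r^2\log^{-3}(1/r)&&\text{for all $y\in X[0,T]$ and all $\rho\leq r\leq r_0$}.
\end{align*}
Fix such an $X$, a point $y\in X[0,T]$ and $r\in[\rho,r_0]$, and put $m=\nu(\D(y,r))$. Start $X'$ within $r+\delta$ of $y$. Let $Z$ be the sum of $\nu(\{X'_t\})$ over its visits to $\D(y,r)$ before it leaves $\D(y,2r)$. The Green's function of this disc is bounded below on $\D(y,r+\delta)$ and has a logarithmic singularity. Hence
\[
cm\leq\bbE Z\leq C\sum_{j\geq0}\min\{m,\,4^{-j}r^2\log^3(2^j/r)\}\leq Cm\log\log(1/r).
\]
The Markov property gives $\bbE Z^2\leq Cm\log\log(1/r)\,\bbE Z$. By the Paley--Zygmund inequality, $Z\geq cm/2$ with probability at least $c'/\log\log(1/r)$.

Stop $X'$ when it first comes within $\rho$ of some $y\in X[0,T]$, and make this trial successively for $r=\rho,2\rho,4\rho,\ldots$ up to $r_0$. The sum of the lower bounds diverges as $\rho\to0$, so for small $\rho$ some trial succeeds with probability at least $1-\eta/3$. If $r_0$ is small, all the trials end within time $\tau$ with probability at least $1-\eta/3$.
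\end{proof}

We apply this lemma to two disjoint time windows of one walk, or of one or two loops of the soup. The latter is allowed because a bridge observed for a fixed proportion of its lifetime has bounded density with respect to a walk. The conclusion is as follows. Suppose the paths are coupled to converge almost surely to Brownian paths. On the event that the Brownian images of two disjoint open windows intersect, $\delta^2$ times the number of discrete intersections is bounded away from zero in probability.

We also recall that two such Brownian images have infinitely many points in common if they have any. Indeed, a planar Brownian motion that hits a continuum immediately hits it again at other points.

\subsection{Rewiring a ring}\label{sec:rewire}

In this subsection we rescale so that $B$ has centre $0$ and radius $1$. We take the zero-boundary field in $[-50,50]^2$, so that all the paths are loops. We show that a bounded number of changes to the wiring will seal $B$, and that there are many ways to make them.

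Let $b$ be a disc, and let $2b$ be the concentric disc of twice the radius. A \textbf{$b$-strand} is a maximal subpath in $2b$ that visits $b$ and belongs to a loop leaving $2b$. A \textbf{$b$-switch} takes two visits to one vertex of $b$, made by different $b$-strands, and pairs the four steps involved in one of the two other ways. The inverse of a $b$-switch is again a $b$-switch. Let $N_b$ be the number of $b$-switches available. For fixed $b$ and $q$,
\begin{equation}\label{eq:moments}
\bbE\bigl[(\delta^2N_b)^q\bigr]\leq C(b,q).
\end{equation}

To see this, note that the loops crossing $2b\setminus b$ have bounded total mass and that their numbers of crossings have geometric tails. So the number of strands has bounded moments. Given their endpoints the strands are independent, and each of them, from its first point $x_0$ in $b$, is a walk conditioned on its exit point. By the Harnack inequality, the expected product of its numbers of visits to $x_1,\ldots,x_q\in b$ is at most
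\[
C\sum_\pi\prod_{i=1}^qG_{2b}(x_{\pi(i-1)},x_{\pi(i)}),
\]
where $G_{2b}$ is the Green's function and $\pi$ ranges over permutations with $\pi(0)=0$. Now \eqref{eq:moments} follows from Cauchy--Schwarz and the bound $\sup_x\sum_yG_{2b}(x,y)^2\leq C\delta^{-2}$.

\begin{lemma}\label{lem:rewire}
Every sequence $\delta\to0$ has a subsequence with the following property. For each $\eta>0$ there are $K_0<\infty$, $c>0$, and a finite list of tuples of discs $(b_1,\ldots,b_j)$, with $2b_1,\ldots,2b_j$ disjoint, such that the following holds with probability at least $1-\eta$ for small $\delta$. For some tuple in the list there are sets $\Sigma_i$ of $b_i$-switches, each of size at least $c\delta^{-2}$, such that performing any one switch from each $\Sigma_i$ makes $B$ $K_0$-sealed.
\end{lemma}

\begin{proof}
We ignore signs, which only makes sealing harder.

\medskip
\noindent\textbf{Step 1: small loops with cut points.} Root each loop uniformly. Call a loop of $2N$ steps \emph{pinched} if its first $N$ steps have a cut time in $[c_0N,(1-c_0)N]$, and mark the first such time. Lawler \cite{La} proved that, for a suitable $c_0>0$, an $N$-step planar walk has such a cut time with probability bounded below. By the local central limit theorem, a proportion bounded below of the loops of each large length are pinched.

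The rescaled soup converges to the Brownian loop soup \cite{LT}. Passing to a subsequence, we may assume that the soup and its marks converge almost surely. The marked limit is a Poisson process whose intensity is translation invariant, apart from the restriction to the square.

Let $\ell:[0,T]\to\R^2$ be a limiting loop with mark $t$, and put $x=\ell(t)$. Lemma \ref{lem:meet} gives
\[
\ell[0,t]\cap\ell[t,T/2]=\{x\}.
\]
The discrete mark depends only on the first half of the loop. A planar path is unlikely to return very close to its starting point, or to pass very close to a given point. So for some $c_1>0$, a proportion of the loops that is bounded below, uniformly in the scale, are marked and satisfy $\operatorname{dist}(x,\ell[T/2,T])\geq c_1\sqrt T$.

Choose arcs $\gamma\subseteq\ell[0,T/2]$ and $\gamma'\subseteq\ell[T/2,T]$ from $\ell(0)$ to $\ell(T/2)$, measurably and equivariantly under translation and scaling. The arc $\gamma$ passes through $x$, running in $\ell[0,t]$ before $x$ and in $\ell[t,T/2]$ afterwards. The component of $\gamma\setminus\gamma'$ containing $x$, closed up by a subarc of $\gamma'$, is a Jordan curve. Only finitely many components have diameter at least $c_1\sqrt T$. Hence the enclosed area divided by $T$ is bounded below by a positive random variable whose law does not depend on $T$.

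By translation invariance, on each dyadic scale the mass of the marked loops whose Jordan curve surrounds a given point is bounded below. Different scales are independent. Thus any given point is almost surely surrounded by the Jordan curves of arbitrarily small marked loops.

\medskip
\noindent\textbf{Step 2: a finite graph.} Consider the limiting loops that are not contained in $R_B$. Their visits to the closure of $B(15,16)$ are covered by the interiors of finitely many disjoint closed time intervals whose images lie in $R_B$. We call these intervals \emph{segments}. We take their ends at rational fractions of the lifetimes, so that the images of the ends are simple points.

Let $\Gamma$ be the union of the images of the segments. Its components are arcwise connected. Adding one arc at a time, we find a finite topological forest $F\subseteq\Gamma$ that connects the two ends of each segment. Choose an open circular annulus $A$, with closure in $B(15,16)$, that contains no vertex of $F$. Only finitely many components of $F\cap A$ cross $A$. Call them $\alpha_1,\ldots,\alpha_q$, and choose disjoint discs in $A$, the $i$th of which is centred on $\alpha_i$ and meets $F$ only in $\alpha_i$.

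The loops contained in $R_B$ are independent of $\Gamma$. By Step 1, the $i$th disc contains a marked loop $\ell_i$ whose Jordan curve surrounds the centre of the disc. Its marked point $x_i$ is not in $\Gamma$, since $\Gamma$ has zero area. The first and last points of $\alpha_i$ on this Jordan curve are distinct. Replace the part of $\alpha_i$ between them by the arc of the Jordan curve that contains $x_i$, and continue to call the resulting forest $F$.

Let $F_1,\ldots,F_m$ be the closures of the components of $F\setminus\{x_1,\ldots,x_q\}$. None of them meets both boundary circles of $A$.

\medskip
\noindent\textbf{Step 3: thickening.} Choose $\vartheta>0$ so small that the discs $\D(x_i,3\vartheta)$ are disjoint, and that in each of them $F$ consists of a part lying in the first half of $\ell_i$ before the mark and a part lying in the first half after it, one on each side of $x_i$. Put $F^\circ=F\setminus\bigcup_i\D(x_i,\vartheta)$. Choose $\eps>0$ much smaller than $\vartheta$, than the distance from $A$ to $\partial B(15,16)$, and than $\operatorname{dist}(F_l\cap F^\circ,F_{l'})$ for all $l\neq l'$.

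We colour some of the times of the segments and of $\ell_1,\ldots,\ell_q$. A time receives colour $l$ in either of two cases:
\begin{itemize}
\item its image is at distance less than $\eps$ from $F_l\cap F^\circ$;
\item it lies in the open first half of some $\ell_i$, on a side of the mark that corresponds to $F_l$, and its image is at distance less than $\eps$ from $F_l\cap\overline{\D}(x_i,\vartheta)$.
\end{itemize}
By the choice of $\eps$, no time receives two colours. The coloured times together with the $q$ marks form a relatively open set $U$. It contains the ends of the segments, and $F$ is covered by the image of a compact subset of $U$.

Two times with different colours either have images at distance at least $\eps$, or lie on opposite sides of a mark in the first half of the same $\ell_i$. Now take the discrete steps with times in $U$, and delete the $q$ steps at the discrete marks. Since those marks are cut times, for small $\delta$ each remaining component lies within $2\eps$ of a single $F_l$. In particular, no component crosses $B(15,16)$.

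\medskip
\noindent\textbf{Step 4: switching.} The forest $F$ is covered by the images of finitely many closed intervals in $U$. Hence the two ends of each segment are linked by a finite chain of components of $U$ in which consecutive images intersect. Choose a double point for each intersection required. By the remark at the end of Section \ref{sec:stab}, we may take these points to be distinct.

Around each chosen point take a small rational disc $b$, so that the discs $3b$ are disjoint and the two visits lie on different strands even of $3b$. Around the two times take small rational windows, contained in $U$, whose images lie in $b$. By Lemma \ref{lem:meet}, $\delta^2$ times the number of discrete intersections of each pair of windows is bounded away from zero in probability.

Select any one intersection for each pair of windows. This turns the discrete segments and $\ell_1,\ldots,\ell_q$ into a finite graph whose edges are subpaths. The selected intersections have degree four, and the ends of the segments have degree one. The combinatorial type of this graph does not depend on the selection.

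For each segment, take a path in this graph that joins its two ends and uses only times in $U$. Let $J$ be the sum of these paths modulo two. It has odd degree exactly at the ends of the segments. At each selected intersection, make a switch if one is needed to pair the edges of $J$ with each other. The edges outside $J$ then form closed loops inside $R_B$. So the loops that leave $R_B$ now visit $B(15,16)$ only along $J$, and Step 3 shows that $B$ is $q$-sealed.

Finally, $q$, the discs and the windows range over a countable set. They therefore lie in a fixed finite set with probability at least $1-\eta/2$, and we choose $K_0$ and $c$ accordingly.
\end{proof}

\subsection{The coupling}\label{sec:coupling}

Fix parameters $K$, $n$ and $p,\lambda,\theta\in(0,1/4)$, and put
\[
\alpha=\lambda/n,\qquad s=\frac{\alpha p}{1-\alpha+\alpha p},\qquad T(u)=s+(1-s)u.
\]
We process the cells of levels $2n,2n-1,\ldots,n+1$ in that order. Within a level we order them by the residue class of $x_B/r_B$ modulo $1000\Z^2$. Two distinct cells of the same level $k$ are \textbf{neighbours} if their centres are within $100r_k$. We assume that $\delta$ is much smaller than $r_{2n}$. The construction uses three independent families of auxiliary variables.

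\medskip
\textbf{Labels.} Join two adjacent lattice faces if the edge between them is not positive, and call the resulting components \textbf{dual clusters}. If the dual clusters are given independent fair spins, the edges between opposite spins form a uniform even subgraph of the positive edges.

Give each face a uniform rank and a fair spin, and let each dual cluster take the spin of its face of lowest rank. Give each edge a uniform variable, which determines its current from its parity and the field. The positive current is now a function of $\phi$ and these labels.

This function is not local, so we make the following definition. Form dual clusters using only the faces in $Q_B$. A current is \textbf{admissible for $B$} if it arises by giving arbitrary spins to the clusters that touch the boundary of $Q_B$, and using the rule above for the others. The set of admissible currents depends only on the field and labels in $Q_B$. The true current is admissible. A current admissible for $B$ is admissible for every $C$ with $Q_C\subseteq Q_B$.

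\medskip
\textbf{Coordinates.} Let $\chi_B$ be a rescaled translate of a fixed smooth function with values in $[0,1]$, equal to $1$ near $B[2]$ and supported in the interior of $B[3]$. Then $\cE(\chi_B,\chi_B)\leq C$.

To make the bumps of one level orthogonal, we enlarge the Gaussian space by a standard Gaussian vector $\zeta$. It has a basis vector $e_B$ for each cell, and a basis vector $e_{BC}$ for each pair $B<C$ of cells of the same level with $B[3]\cap C[3]\neq\emptyset$. The Cameron--Martin vectors
\[
v_B=\Bigl(\chi_B,\ e_B+\sum_{C>B}e_{BC}-\sum_{C<B}\cE(\chi_B,\chi_C)\,e_{CB}\Bigr)
\]
of any one level are orthogonal, and $1\leq\|v_B\|\leq C$.

Let $\xi_B$ be the standard Gaussian coordinate of $(\phi,\zeta)$ in the direction $v_B$. With $\Phi$ the normal distribution function, put
\[
u_B=\frac{\Phi(\xi_B)-\theta}{1-\theta}.
\]
Conditioned to be positive, $u_B$ is uniform on $(0,1)$. To \emph{change $u_B$} means to add a multiple of $v_B$ to $(\phi,\zeta)$. This leaves the other coordinates of the same level unchanged. Raising $u_B$ by $\Delta$ raises the field, and by at least $\Delta/C$ on $B[2]$.

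\medskip
\textbf{Types.} Each cell has an independent type $\tau_B\in\{0,\s,\f\}$, with $\bbP(\tau_B=\s)=\alpha p$ and $\bbP(\tau_B=\f)=\alpha(1-p)$. Thus $\bbP(\tau_B=\s\mid\tau_B\neq\f)=s$.

The \textbf{state} consists of the present value of $(\phi,\zeta)$, the labels, and the set of cells of type $\f$. Only $(\phi,\zeta)$ changes during the procedure. The variables attached to a cell are regarded as located at its centre.

\medskip
\textbf{Reweighting.} The procedure will declare some cells of nonzero type to be \textbf{used}, and no two used cells will be neighbours. If $\mu$ is a law on the wirings of a current and $\mu(\cI_C)\geq p$, define the probability measures
\begin{equation}\label{eq:reweight}
\mu^{\s}=\mu(\,\cdot\mid\cI_C),\qquad\mu^{\f}=\frac{\mu-p\mu^{\s}}{1-p},\qquad\text{so that}\qquad\mu=p\mu^{\s}+(1-p)\mu^{\f}.
\end{equation}
To \emph{reweight} by a list of used cells, start from the uniform law and replace $\mu$ by $\mu^{\tau_C}$ for each $C$ of the list in turn.

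Each operation multiplies the density by a function of the pairings in $R_C$. The result is therefore a product over the connected components of the union of the used rings. Since used cells of one level are not neighbours, induction on the level shows that the components formed by levels finer than $k$ have diameter at most $50r_{k+1}$, provided that $L$ is large.

\medskip
\textbf{The procedure.} Suppose that the levels finer than $k$ have been processed, and that the following holds.
\begin{itemize}
\item[(L)] The state determines the initial field, the used cells so far, and their types. Both the procedure so far and this recovery are local with range at most $r_k/10$.
\end{itemize}

Let $B$ have level $k$, and recover the initial field and the used cells. For each current admissible for $B$, reweight by the finer used cells whose components meet $R_B$. We call $B$ \textbf{good} if the resulting law satisfies $\mu(\cI_B)\geq p$ for every admissible current. Used cells will always be good, so by induction every reweighting here is legitimate.

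By (L), goodness is a function of the state in $B(9,22)$ that does not involve the $\zeta$ variables or the types of level $k$. In particular, \emph{it does not depend on $u_B$}.

When its turn comes, we call $B$ \textbf{active} if the following three conditions hold.
\begin{enumerate}
\item[(a)] No earlier neighbour $C$ has $\tau_C=\f$ or $u_C\in(0,s)$.
\item[(b)] For every set of earlier neighbours $C$ with $u_C>s$, the cell $B$ is good in the state obtained by applying $T^{-1}$ to their coordinates.
\item[(c)] $u_B>0$.
\end{enumerate}
If $B$ is active, we change $u_B$ to
\[
T(u_B)\ \text{ if }\tau_B=0,\qquad su_B\ \text{ if }\tau_B=\s,\qquad u_B\ \text{ if }\tau_B=\f.
\]
Otherwise we do nothing. An active cell is \textbf{used} if $\tau_B\neq0$, and is an \textbf{obstacle} if $\tau_B=\s$.

Condition (a) ensures that used cells are not neighbours. One of the sets in (b) consists of the neighbours to which $T$ was really applied, so active cells are good in the state at the start of their level.

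Conditions (a) and (b) do not depend on $u_B$, and the step preserves the sign of $u_B$. We can therefore tell from the new state whether $B$ was active. If it was, and $\tau_B\neq\f$, then its type is $\s$ exactly when the new coordinate is less than $s$. So the step can be inverted.

Each of the $10^6$ residue classes gives a map which, like its inverse, has range at most $200r_k$. Thus (L) propagates to the next level if $L$ is a sufficiently large universal constant. We fix such an $L$. We write $\phi$ for the initial field and $\phi'$ for the final one.

\begin{lemma}\label{lem:coupling}
\begin{enumerate}
\item Each step preserves the law of the state. In particular, $\phi'$ is a field with boundary value $a$.
\item For bounded $f$, the $L^2$ norm of $\delta^2\sum_xf(x)(\phi'-\phi)(x)$ is at most $C(S)\|f\|_\infty r_n$.
\item Reweight the uniform wiring of the true current by all the used cells, and sample $W$ from the result. Then $W$ is uniform given $\phi$, $\zeta$, the labels and the set $\{C:\tau_C\neq0\}$. Moreover, every obstacle is $K$-sealed.
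\end{enumerate}
\end{lemma}

\begin{proof}
Condition on all of the state except $u_B$. Suppose that (a) and (b) hold and that $\tau_B\neq\f$. On the event $u_B>0$, a uniform variable is sent to a uniform point of $(0,s)$ with probability $s$, and to a uniform point of $(s,1)$ otherwise. This proves the first claim.

Next condition on all of the state except the coordinates of one residue class. Conditions (a) and (b) are then determined for the whole class. The increments of its variables $\xi_B$ are independent and centred, with variance at most $4$. The class has at most $C(S)r_k^{-2}$ cells, and each bump has area at most $Cr_k^2$. So the class contributes at most $C(S)\|f\|_\infty r_k$ in $L^2$. Summing over classes and levels proves the second claim.

For the third, condition on the listed variables and reveal the nonzero types in order. Each is $\s$ with probability $p$, and whether a cell is active depends only on the types of earlier cells. By \eqref{eq:reweight}, the successive laws form a martingale started at the uniform law. Each law is absolutely continuous with respect to the previous one, so an event $\cI_B$ that has been given probability one keeps it.
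\end{proof}

We next show that a cell is likely to be good, however many finer levels there are.

\begin{lemma}\label{lem:good}
Rescale so that $B$ has centre $0$ and radius $1$, and let $\phi$ be the zero-boundary field in $[-50,50]^2$. Run the procedure on the finer cells centred in $B(5,30)$. If $\delta,p,\lambda\to0$ and $K\to\infty$, with $n$ and $\theta$ varying arbitrarily, then $\bbP(B\text{ is good})\to1$.
\end{lemma}

\begin{proof}
It suffices to argue along a subsequence given by Lemma \ref{lem:rewire}. Call a dual cluster of the whole square \emph{big} if it meets $B(13,18)$ and leaves $B(12,19)$. Let $\n^*$ be the current obtained by giving the big clusters fresh independent spins, completed by an independent negative part. Then $(\phi,\n^*)$ has the law described in Section \ref{sec:field}, and $\n^*$ is admissible for all the finer cells.

Let $\mu$ be the uniform law on the wirings of $\n^*$, reweighted by all the finer used cells, and sample $W$ from $\mu$. The proof of Lemma \ref{lem:coupling}(3) shows that $W$ produces a loop soup that is independent of $\{C:\tau_C\neq0\}$.

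\medskip
\noindent\textbf{Step 1: one current.} We claim that $\bbP(\mu(\cI_B)<p)\to0$. Fix $\eta$ and apply Lemma \ref{lem:rewire}. A given vertex lies in the ring of some cell of nonzero type with probability at most $C\alpha n=C\lambda$. Call a switch \emph{free} if its vertex lies in no such ring. By Markov's inequality, with probability $1-o(1)$ at least half of each $\Sigma_i$ is free.

Free switches do not change the $\mu$-probability of a wiring. A given wiring can be reached from at most $\prod_iN_{b_i}$ others by one $b_i$-switch for each $i$. Let $E$ be the event that a given tuple $(b_1,\ldots,b_j)$ works with at least half of each $\Sigma_i$ free. Counting in two ways gives, once $K\geq K_0$,
\[
(c/2)^j\,\bbP\bigl(E,\ \mu(\cI_B)<p\bigr)\leq\bbE\Bigl[\mathbf 1\bigl(W\in\cI_B,\ \mu(\cI_B)<p\bigr)\prod_{i=1}^j\delta^2N_{b_i}\Bigr]\leq C\sqrt p.
\]
The last inequality uses Cauchy--Schwarz and \eqref{eq:moments}. Summing over the finite list shows that the limit superior of $\bbP(\mu(\cI_B)<p)$ is at most $\eta$. This proves the claim.

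\medskip
\noindent\textbf{Step 2: all spins of the big clusters.} The number of big clusters is tight. Indeed, each of them crosses $B(12,13)$ or $B(18,19)$. Suppose that $m$ of them cross the same annulus, and choose a dual crossing in each. These crossings divide the annulus into sectors whose sides are not crossed by any positive step. If the two sides of a sector have opposite spins, then the positive current across a dual path joining them is odd, so some loop crosses the annulus within that sector. The number of crossings of the annulus by the soup therefore dominates a $\operatorname{Binomial}(m-1,1/2)$ variable. Since the number of crossings is tight, so is $m$.

Let $\mathcal G(\phi)$ be the event that $\mu(\cI_B)\geq p$ for every assignment of spins to the big clusters. For each $m$,
\[
\bbP(\mathcal G(\phi)^c)\leq\bbP(\text{there are more than $m$ big clusters})+2^m\,\bbP(\mu(\cI_B)<p).
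\]
Hence $\bbP(\mathcal G(\phi))\to1$.

\medskip
\noindent\textbf{Step 3: all admissible currents.} Let $g\geq0$ be smooth, with compact support in $B(10,12)\cup B(19,21)$, and equal to $1$ near the circles of radii $11$ and $20$. Put $\tilde\phi=\phi+Mg$. If $M$ is large, then with probability close to one $\tilde\phi$ is positive on a circuit near each of these circles. For fixed $M$, contiguity gives $\bbP(\mathcal G(\tilde\phi))\to1$.

Suppose that both events occur, and take any spin assignment that is admissible for $B$ under $\phi$. A big cluster of $\tilde\phi$ lies between the two circuits. Since $\tilde\phi\geq\phi$, it lies in a single dual cluster of $\phi$ in $Q_B$, so the assignment is constant on it. Any other cluster of $\tilde\phi$ that meets $B(13,18)$ is a cluster of $\phi$ inside $B(12,19)$, and has the spin prescribed by the labels.

Thus on $B(13,18)$ our assignment agrees with one of those covered by $\mathcal G(\tilde\phi)$. The two fields agree there, and by (L) they give the same used cells near $R_B$. Hence $\mu(\cI_B)\geq p$ for our assignment, and $B$ is good.
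\end{proof}

\subsection{Proof of Proposition \ref{prop:descent}}\label{sec:descent}

We must show that the field is raised at every relevant point, not just at typical ones. We do this by a union bound, using the near-independence of the field on nested annuli; compare \cite{MQ}.

Fix $z_0\in r_{2n}\Z^2\cap D_1$. For $n<k\leq2n$, let $B_k$ be a cell of level $k$ with centre nearest to $z_0$. The annuli $A_{B_k}$ are disjoint, and every point within $r_{2n}$ of $z_0$ lies in every $B_k[2]$. Let $\mathfrak h_k$ be the harmonic extension of the initial field into $A_{B_k}$, and let $\psi_k$ be the field at the start of level $k$. We define three kinds of failure at level $k$, each in terms of the initial field or the state at the start of that level.
\begin{itemize}
\item $E^1_k$: the oscillation of $\mathfrak h_k$ on $B_k(3/2,39)$ exceeds a constant $M_1$.
\item $E^2_k$: the event $E_k^1$ does not occur, $\psi_k<H$ on a path crossing $Q_{B_k}$, and $B_k$ is not \emph{robust}. Here $B$ is robust if $0<u_B<1-\theta$ and $B$ is good in every state obtained by applying $T$, $T^{-1}$ or the identity to the coordinate of each neighbour. We apply $T$ only on $(0,1)$ and $T^{-1}$ only on $(s,1)$.
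\item $E^3_k$: either $B_k$ or one of its neighbours has nonzero type, or some neighbour has its coordinate in $(0,s)$.
\end{itemize}

\begin{lemma}\label{lem:LD}
We can choose $M_1,K,p,\lambda,\theta$ independently of $n$ so that the following holds for large $n$, and for $\delta$ small depending on $n$. For each $z_0$ and each $i\in\{1,2,3\}$, the probability that $E^i_k$ occurs for at least $n/8$ values of $k$ is at most $L^{-5n}$.
\end{lemma}

\begin{proof}
Fix $\eta>0$ with $2\eta^{1/8}\leq L^{-5}$.

\medskip
\noindent\textbf{The first kind.} The standard Green's function and gradient estimates for discrete harmonic functions show that each oscillation has bounded expectation. They also show that the corresponding oscillation for a deterministic function is at most a constant times the square root of its energy in $A_{B_k}$. The annuli are disjoint, so the sum of the $n$ oscillations has mean at most $Cn$ and is $C\sqrt n$-Lipschitz in the Cameron--Martin norm. Gaussian concentration gives the claim when $M_1$ is large.

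\medskip
\noindent\textbf{The second kind.} Condition on the initial field outside the annuli, and write $B=B_k$. The goodness of $B$ can be affected only by neighbours $C$ such that $C[3]$ meets $B(9,22)$. The coordinate $u_B$ involves the field only on $B(2,3)$. So by (L), the event $E^2_k$ depends only on the initial data in $A_B$ and on the $\zeta$ variables of level $k$ near $z_0$. These events are therefore conditionally independent, and it suffices to bound each conditional probability by $\eta$. We may assume that $E^1_k$ does not occur.

By (L), the state on $B(3/2,39)$ at the start of level $k$ is unchanged if we process only the finer cells $C$ with $C[200]\subseteq A_B$. For such cells $\cE(\mathfrak h_k,\chi_C)=0$, so the proof of Lemma \ref{lem:coupling}(1) applies under the conditional law. Hence the state on $B(3/2,39)$ has the same conditional law as it had initially.

In particular, $\xi_B$ is Gaussian with variance bounded above and below, and with mean at most $|\cE(\mathfrak h_k,\chi_B)|\leq CM_1$ in absolute value. We choose $\theta$ so that $0<u_B<1-\theta$ with conditional probability at least $1-\eta/2$.

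The coordinates of the neighbours that can affect goodness are still independent standard Gaussians under the conditional law. Applying $T^{\pm1}$ to one of them multiplies the density by at most $2$. The second requirement in the definition of robustness thus fails with conditional probability at most $C_1$ times that of $B$ not being good, where $C_1$ is universal.

Choose a large constant $M_2$. There are three cases.
\begin{itemize}
\item If $\mathfrak h_k\geq M_2$ on $B(3/2,39)$, then with conditional probability at least $1-\eta$ there is a circuit around $Q_B$ on which $\psi_k>H$. This rules out $E^2_k$.
\item If $\mathfrak h_k\leq-M_2$ there, then with conditional probability at least $1-\eta/(2C_1)$ the initial field is negative on a circuit around $R_B$. No positive path can then cross the ring, so $B$ is good.
\item Otherwise $|\mathfrak h_k|\leq M_1+M_2$ there. By contiguity and Lemma \ref{lem:good}, we can choose $K,p,\lambda$ so that $B$ is good with conditional probability at least $1-\eta/(2C_1)$ whenever $\delta/r_k$ is small.
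\end{itemize}
In each case $E^2_k$ has conditional probability at most $\eta$. The probability of at least $n/8$ failures is at most $2^n\eta^{n/8}\leq L^{-5n}$.

\medskip
\noindent\textbf{The third kind.} Condition on the initial field, the labels, and all variables attached to finer levels. This determines $\psi_k$ and the events $E^3_j$ with $j>k$. Each $\xi_C$ of level $k$ is still Gaussian with variance bounded below, because of the term $e_C$ in $v_C$. The condition $u_C\in(0,s)$ confines it to an interval of length at most $C(\theta)s$. So $E^3_k$ has conditional probability $O(1/n)$. This is at most $\eta$ for large $n$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
We may assume that $\eps<1$. Fix the parameters as in Lemma \ref{lem:LD}, and sample the wiring as in Lemma \ref{lem:coupling}(3). There are $O(L^{4n})$ choices of $z_0$. So with probability tending to one, every $z_0$ has at least $n/2$ levels with no failure. We work on this event.

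Let $\gamma'$ be a path in $\{\phi'<H\}\cap D_1$ of diameter at least $100r_n$. Let $z\in\gamma'$ lie outside $C[4]$ for every obstacle $C$, and choose $z_0$ within $r_{2n}$ of $z$. Only obstacles lower the field, so no step lowers it at $z$.

Consider a level $k$ with no failure. No obstacle of level $k$ affects $Q_{B_k}$, because $E^3_k$ does not occur. No coarser obstacle $C$ affects it either, because $z\notin C[4]$ while $\chi_C$ is supported in $C[3]$. Hence $\psi_k\leq\phi'$ on $Q_{B_k}$.

The path $\gamma'$ crosses this annulus, and neither $E^1_k$ nor $E^2_k$ occurs, so $B_k$ is robust. Since $E^3_k$ does not occur either, $B_k$ is active and has type $0$. Its coordinate is raised by $s(1-u_{B_k})\geq s\theta$. Summing over these levels gives
\[
\phi'(z)-\phi(z)\geq\frac n2\cdot\frac{s\theta}{C}\geq\frac{\lambda p\theta}{2C}=:c.
\]
This constant does not depend on $n$, $h$ or $\eps$.

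By Lemmas \ref{lem:shadow} and \ref{lem:coupling}, with probability tending to one as $n\to\infty$, every path in $\{\phi<h\}\cap D_2$ of diameter at least $\eps$ is $\eps$-shadowed by a path $\gamma'$ in $\{\phi'<h\}$. The cluster found in the proof of Lemma \ref{lem:shadow} has diameter at least $\eps/2$, so we may take $\gamma'$ to have diameter at least $\eps/2$ as well. By the preceding argument, $\phi<h-c$ on $\gamma'$ outside the discs $C[4]$ of the obstacles. All obstacles are $K$-sealed, which completes the proof.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:main}}\label{sec:complete}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We construct barriers, use them to cut the excursions, and then pass to the walk.

\medskip
\noindent\textbf{Barriers.} Fix $a$, a small $\eps>0$, and a segment in $[-S+3,S-3]^2$. We claim that there are $K$ and a finite range of levels, with radii at most $\eps/100$, such that the following holds for small $\delta$. With probability at least $1-\eps$, the segment is $\eps$-shadowed by a path in the union of $\{\phi<0\}$ and the discs $B[5]$ of the $K$-sealed cells of these levels.

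Choose $H$ so that with probability at least $1-\eps/2$ the segment is $\eps/2$-shadowed by a path in $\{\phi<H\}$. Take $c$ and $K$ from Proposition \ref{prop:descent}, and put $m=\lceil H/c\rceil$. For $j=1,\ldots,m$, apply the proposition with $h=H-(j-1)c$ and with parameters $\eps_j,n_j$ chosen successively so that
\[
\eps_j\leq\frac{\eps}{10m},\qquad \eps_j\leq\frac{r_{2n_{j-1}}}{3m}\quad(j\geq2),\qquad 100r_{n_j}\leq\eps_j.
\]

We show by induction that after $j$ applications there is a path made of finitely many pieces, each lying in $\{\phi<H-jc\}$ or in a single disc $B[4+j/m]$ of a sealed cell. To pass from $j-1$ to $j$, replace each piece of the first kind by its shadow if its diameter is at least $\eps_j$, and discard it otherwise. Enlarging the old discs closes all the gaps. Since there are finitely many discs, the new path can be shortened so that it again has finitely many pieces.

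Each application moves the ends of the path, and enlarges the neighbourhood containing the path and its discs, by at most $3\eps_j$. The case $j=m$ gives the claim.

\medskip
\noindent\textbf{Cutting the excursions.} Construct barriers along all the lines of a fine square grid in $[-S+3,S-3]^2$, with a tolerance much smaller than the grid spacing. For every sealed cell of the levels involved, delete the at most $K$ steps that witness the sealing. The number of deleted steps is bounded independently of $\delta$.

Consider a path in $[-S+4,S-4]^2$ made of steps of excursions, with diameter more than ten grid spacings. It must meet a barrier. It is positive, so it does so in a disc $B[5]$ of a sealed cell. It then crosses $R_B$, and hence uses a deleted step.

We have shown the following. For any $a$, $S$ and $\eps$, with probability at least $1-\eps$, a bounded number of deletions leaves no path of diameter more than $\eps$ in the trace of the excursions in $[-S+4,S-4]^2$.

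\medskip
\noindent\textbf{The planar walk.} Given $n$, choose $\delta$ with $1\leq n\delta^2<4$. Take $S$ so large that an $n$-step walk on $\delta\Z^2$ started in the unit disc is likely to stay in $[-S+4,S-4]^2$. Then take $a$ so large that some excursion is likely to visit the unit disc.

Choose one such excursion at random and orient it at random. From its first visit to the disc it is a simple random walk stopped at $\partial D$. The property in the theorem is translation invariant and passes to subgraphs, so the theorem follows for $d=2$ and large $n$. Small $n$ are handled by increasing $N$.

\medskip
\noindent\textbf{Higher dimensions.} For $2\leq i\leq d$, project the walk onto coordinates $1$ and $i$ and omit the null steps. This gives a planar simple random walk with at most $n$ steps. Delete the steps supplied by the planar theorem for each of these $d-1$ projections. Every remaining component projects into a single component in each of them, and so has diameter at most $\sqrt d\,\eps\sqrt n$. Since $\eps$ is arbitrary, this proves the theorem.
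\end{proof}

\section{Brownian motion}\label{sec:BM}

\begin{proof}[Proof of Theorem \ref{thm:BM}]
We prove a slightly stronger statement. The interval $[0,1]$ can be divided into finitely many intervals, and these can be coloured, so that the images of the colour classes have the required properties. The case $d\geq3$ then follows by taking the common refinement of the colourings of $d-1$ planar projections. So let $d=2$.

\medskip
\noindent\textbf{Finite intersections.} Fix $0<\eta<\eps$ and apply Theorem \ref{thm:main} with parameter $\eta/2$. The deleted steps divide time into at most $N+1$ intervals. Colour these according to the component in which they lie.

Along a subsequence, we may assume that the rescaled walk, the division times, the colouring, and the indicator of the event in the theorem all converge almost surely. With probability at least $1-\eta$, each limiting colour class has an image of diameter at most $\eps$.

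Open intervals of different colours have disjoint images. Otherwise Lemma \ref{lem:meet}, applied to rational windows, would give an intersection of two different discrete components. So the closed images of two colour classes can meet only at the images of division times. Letting $\eta\to0$ shows that such a colouring exists almost surely.

\medskip
\noindent\textbf{The common points are simple.} This is a standard consequence of the values of the intersection exponents; compare \cite{BL}. Lawler, Schramm and Werner \cite{LSW} proved that two packets of $j$ and $l$ independent Brownian crossings of an annulus with ratio of radii $\rho$ are disjoint with probability $\rho^{\xi(j,l)+o(1)}$ as $\rho\to0$, where
\[
\xi(1,3)=\frac{13+\sqrt{73}}8>2,\qquad\xi(2,2)=\frac{35}{12}>2.
\]

Suppose that a point $w$ lies in the images of two colour classes and is visited more than once. The points $Y_0$ and $Y_1$ are almost surely simple, so each visit to $w$ has a short incoming arm and a short outgoing arm, each of a single colour. We can choose two visits whose four arms do not all have the same colour. These arms split into two nonempty families that are disjoint away from $w$.

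Hence there is a rational $r>0$ with the following property. For every small $\rho$, some point $z\in\rho\Z^2$ near $w$ is the centre of an annulus, with radii $2\rho$ and $r$, that has four crossings forming two disjoint nonempty packets.

For a fixed annulus, the number of crossings has moments bounded by powers of $\log(1/\rho)$. Given their endpoints, the crossings are independent Brownian excursions. By the Harnack inequality, the conditioning on the endpoints costs only a constant factor once we pass to a slightly smaller annulus. The probability that a given $z$ has the stated property is therefore at most $\rho^{\xi(1,3)+o(1)}$. A bounded region contains $O(\rho^{-2})$ choices of $z$, so letting $\rho\to0$ shows that almost surely no such $w$ exists.
\end{proof}

\end{document}
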